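\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:lin}}
\newtheorem*{introC}{Theorem \ref{thm:gamma}}
\theoremstyle{remark}
\newtheorem{remk}[equation]{Remark}

\newcommand{\comp}{\mathbb C}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Kas}{\mathfrak{KK}}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Kop}{\mathbb K}
\newcommand{\Bop}{\mathbb B}
\newcommand{\CI}{\mathcal{CI}}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\LCI}{\langle\mathcal{CI}\rangle_{\mathrm{loc}}}
\newcommand{\sP}{\mathsf P}
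\newcommand{\sN}{\mathsf N}
\newcommand{\Icat}{\mathfrak I}
\newcommand{\Iloc}{\mathfrak I_{\mathrm{loc}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}

\title[Extensions with torsion]{Linearization and the Baum-Connes conjecture for extensions with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Baum-Connes conjecture with coefficients in (not necessarily self-adjoint) operator algebras is preserved by every extension of countable groups whose kernel has the approximation property. No condition is imposed on the finite subgroups of the quotient. The main step turns the mere validity of the conjecture into a homotopy of linear maps, of which tensor powers can be taken.

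We also show that the existence of the $\gamma$-element and the equality $\gamma=1$ are preserved by all extensions of countable groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Baum-Connes conjecture (BCC) computes the $\K$-theory of a reduced crossed product from the finite subgroups of the acting group. This paper is concerned with its behaviour under an extension
$$1\to N\to G\xrightarrow{\pi}Q\to 1$$
of countable discrete groups. The basic question is whether the conjecture with coefficients for $N$ and for $Q$ implies the conjecture for $G$.

Oyono-Oyono~\cite{OO} and Chabert and Echterhoff~\cite{CE} gave a positive answer when $Q$ is torsion-free. For general $Q$ they have to assume the conjecture for $\pi^{-1}(H)$ for every finite subgroup $H\le Q$. Arano and Kubota~\cite{AK} deduced from their categorical Atiyah-Segal theorem that cyclic $H$ suffice. What remains is therefore the passage from a group to an extension of it by a cyclic group of prime order.

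This last step has resisted. Schick~\cite{Sch} treats certain torsion-free finite extensions by group-theoretic means. Meyer~\cite{Mey25} shows that the step is false for a fixed coefficient algebra, so any proof has to change the coefficients. The hypothesis on $\pi^{-1}(H)$ is still present in the recent work of Zhang~\cite{Zha}. Nishikawa and Petrosyan~\cite{NP} obtain a class closed under extensions by building the step into the definition: they require the conjecture for all finite wreath products $N\wr H$. Invariance under commensurability is proved in \cite{Tau} for the $\tau$-Baum-Connes conjecture, which only sees the part of $\K$-theory localized at the unit element.

We prove the step from a hypothesis on the group $N$ alone. The hypothesis is the usual conjecture, except that the coefficient algebra is allowed to be any closed invariant subalgebra of an $N$-$\Cst$-algebra. We call this the \emph{operator BCC} (Definition \ref{def:op}). It holds for groups with $\gamma=1$, in particular for a-T-menable groups \cite{HK}, and for hyperbolic groups (Proposition \ref{prp:hyp}). We write AP for the approximation property of Haagerup and Kraus~\cite{HKr}.

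\begin{introA}
Let $1\to N\to G\to Q\to 1$ be an extension of countable groups. Assume that $N$ has the AP and satisfies the operator BCC. Then the following hold.
\begin{enumerate}
\item If $Q$ satisfies the operator BCC, for instance if $Q$ is finite, then so does $G$.
\item If $Q$ satisfies the BCC with coefficients, then so does $G$.
\end{enumerate}
\end{introA}

Thus the groups with the AP which satisfy the operator BCC form a class closed under subgroups, commensurability and all extensions.

The idea is to take tensor powers. If $[G:N]=p$, the obstruction to the conjecture for $G$ is essentially the $p$-th tensor power of the obstruction for $N$. The difficulty is that the hypothesis only says that some $\K$-groups vanish. It provides null-homotopies which depend on a $\K$-theory cycle in a non-linear way, and such null-homotopies have no symmetric tensor power. The following theorem removes this difficulty. Its terminology is explained in Definition \ref{def:adm}.

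\begin{introB}
Let $N$ have the AP and let $B$ be a separable nuclear $N$-$\Cst$-algebra with $\K_*((B\otimes A)\rtimes N)=0$ for all $N$-operator algebras $A$. Then, for every finite-dimensional graded subspace $E\subset B\rtimes N$ and every test element $t$, the inclusion of $E$ is stably null-homotopic through $t$-admissible graded linear maps.
\end{introB}

For a suitable $t$, every $t$-admissible map is similar to an almost multiplicative map of completely bounded norm at most $4$. The similarity is neither equivariant nor of controlled norm. It is still sufficient for estimating spectral radii in tensor powers. The homotopies obtained in this way resemble the homotopies through non-unitary representations which Lafforgue~\cite{Laf12} constructs for hyperbolic groups. In this sense, for groups with the AP, a homotopy of Lafforgue's kind exists whenever the operator BCC is true.

For the $\gamma$-element no linearization is needed and there is no restriction on the groups. The next theorem removes the hypothesis on finite subgroups from the results of Emerson and Meyer~\cite{EM} and from Section 6 of \cite{AK}, in the discrete case.

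\begin{introC}
Let $1\to N\to G\to Q\to 1$ be an extension of countable groups. If $N$ and $Q$ have the $\gamma$-element, then so does $G$. If $\gamma_N=1$ and $\gamma_Q=1$, then $\gamma_G=1$.
\end{introC}

We do not settle the question in its original form, where only $\Cst$-coefficients are assumed for $N$. The coefficient algebra in our proof is not self-adjoint, and we have not been able to replace it by a $\Cst$-algebra, or to dispense with the AP.

Several ingredients are borrowed. Tensor powers in $\KK$-theory were studied by Izumi~\cite{Izu} and by Chakraborty, Echterhoff, Kranz and Nishikawa~\cite{CEKN}. Their additivity modulo induced objects is the analogue of a basic property of the norm of Hill, Hopkins and Ravenel~\cite{HHR}. The realization of rational functions by linear pencils goes back to Sch\"utzenberger~\cite{Schu}. The similarity lemma is a form of Rota's theorem~\cite{Rot}; compare \cite{SS}. The expectation that vanishing with all coefficients has a linear explanation was suggested by Efimov's rigidity theorem for localizing motives~\cite{Efi}.

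The plan of the paper is the following. Section \ref{section:2} recalls the Kasparov category and introduces operator algebra coefficients. Section \ref{section:3} treats tensor induction and the $\gamma$-element. Section \ref{section:4}, which does not depend on Section \ref{section:3}, contains the linearization theorem. The two are combined in Section \ref{section:5}. Appendix \ref{section:App} deals with hyperbolic groups.

\section{Preliminaries on the assembly map}\label{section:2}
In this section we fix notation and extend the formulation of the BCC by Meyer and Nest~\cite{MN} to operator algebras. All groups are countable and discrete, all tensor products are minimal and all crossed products are reduced. We write $u_g$ for the canonical unitaries, and $A^+$ for $A$ with a new unit adjoined.

Let $\Kas^G$ be the Kasparov category of separable $G$-$\Cst$-algebras. It is the universal target for homotopy invariant, stable and split exact functors \cite{Tho98,Mey00}. We call an extension \emph{semisplit} if it has an equivariant completely positive contractive section. Semisplit extensions give exact triangles, and up to isomorphism every exact triangle arises in this way.

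Let $\CI$ be the class of algebras induced from finite subgroups and $\LCI$ the localizing subcategory it generates. Let $\CC$ be the subcategory of algebras which are $\KK^H$-contractible for all finite $H\le G$. By \cite{MN} there is an exact triangle
$$\sP_G\to\comp\to\sN_G\xrightarrow{w_G}\Sigma\sP_G,\qquad \sP_G\in\LCI,\quad \sN_G\in\CC .$$
An object $B$ lies in $\LCI$ if and only if $\sN_G\otimes B\cong0$, and in $\CC$ if and only if $\sP_G\otimes B\cong 0$. Restriction to a subgroup preserves both subcategories. The group $G$ \emph{has the $\gamma$-element} if $w_G=0$. This is equivalent to $\KK^G_*(B,B')=0$ for all $B\in\CC$ and $B'\in\LCI$ (Section 8 of \cite{MN}). We write $\gamma_G=1$ if $\sN_G\cong0$.

\begin{lem}\label{lem:nuc}
The object $\sN_G$ is represented by a nuclear $G$-$\Cst$-algebra.
\end{lem}
\begin{proof}
By \cite{Tho00}, an odd Kasparov class is represented by a semisplit extension whose ideal and quotient are stabilizations of the given algebras. Hence the objects isomorphic to nuclear algebras form a localizing subcategory. It contains $\comp$ and all $C_0(G/H)$, so it contains $\sP_G$ by Proposition 9.2 of \cite{MN}.
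\end{proof}

A \emph{$G$-operator algebra} is a closed $G$-invariant subalgebra $A$ of a $G$-$\Cst$-algebra $\tilde A$, which need not be separable. The algebras $A\rtimes G$ and $B\otimes A$ are the closures of the algebraic constructions in $\tilde A\rtimes G$ and $B\otimes\tilde A$ (cf.\ \cite{KR}). For a separable $G$-$\Cst$-algebra $B$ we put
$$F^G_A(B):=\K_*((B\otimes A)\rtimes G).$$

\begin{lem}\label{lem:F}
The following hold.
\begin{enumerate}
\item $F^G_A$ is a homological functor on $\Kas^G$ which commutes with countable direct sums.
\item For $H\le G$ we have $F^G_A(\Ind_H^GB)\cong F^H_A(B)$ and $F^G_{\Ind_H^GA}(B)\cong F^H_A(B)$.
\item Let $\pi:G\to Q$ be a quotient map. For every $G$-operator algebra $A$ there is a $Q$-operator algebra $A'$ with $F^G_A(\pi^*B)\cong F^Q_{A'}(B)$ for all $B$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a semisplit extension $0\to I\to B\xrightarrow{q}B/I\to0$ with section $s$. The maps $s:B/I\to B$ and $\id-sq:B\to I$ induce bounded maps between the crossed products with $\tilde A$, and these preserve the crossed products with $A$. So the latter form an exact sequence of Banach algebras. For a unitary representation $\cH$, the usual untwisting isomorphism identifies $(\Kop(\cH)\otimes B\otimes A)\rtimes G$ with $\Kop(\cH)\otimes((B\otimes A)\rtimes G)$. Now (1) follows from the standard properties of Banach algebra $\K$-theory.

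Both parts of (2) follow from Green's isomorphism $(\Ind_H^G\tilde A)\rtimes G\cong(\tilde A\rtimes H)\otimes\Kop(\ell^2(G/H))$, which respects the subalgebras defined by $A$.

For (3) take $A':=(C_0(Q)\otimes A)\rtimes G$, where $G$ acts on $Q$ from the left and $Q$ acts from the right. The automorphism $f\mapsto(q\mapsto q\cdot f(q))$ of $C_0(Q,B)$ identifies $(B\otimes A')\rtimes Q$ with $(\Kop(\ell^2Q)\otimes\pi^*B\otimes A)\rtimes G$.
\end{proof}

\begin{defn}\label{def:op}
The group $G$ satisfies the \emph{BCC for $A$} if the assembly map $F^G_A(\sP_G)\to\K_*(A\rtimes G)$ is bijective, that is, if $F^G_A(\sN_G)=0$. It satisfies the \emph{operator BCC} if this holds for all $G$-operator algebras $A$.
\end{defn}

When $A$ is a $\Cst$-algebra this is the usual conjecture \cite{MN}. Non-self-adjoint coefficients also occur in the $L^p$ versions of the conjecture \cite{Chu}. If $G$ satisfies the operator BCC, then
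\begin{equation}\label{eq:acyclic}
F^G_A(B)\cong F^G_{B\otimes A}(\sN_G)=0\quad\text{for all $B\in\CC$ and all $A$.}
\end{equation}
By Lemma \ref{lem:F} (2), the operator BCC passes to subgroups.

We use the AP in the following form (\cite{HKr}; see Section 3 of \cite{Suz} for crossed products). If $N$ has the AP, there is a net of finitely supported functions $\varphi_j$ on $N$ such that
\begin{equation}\label{eq:AP}
x=\lim_j\sum_{g}\varphi_j(g)\,x_gu_g
\end{equation}
in norm, for every $N$-$\Cst$-algebra $C$ and every $x\in C\rtimes N$ with Fourier coefficients $x_g$. Weakly amenable groups have the AP, and the AP passes to subgroups and extensions \cite{HKr}.

\section{Tensor induction and the $\gamma$-element}\label{section:3}
Until Theorem \ref{thm:gamma}, $N$ is a normal subgroup of prime index $p$ in $G$. Choose coset representatives $r_1=e,r_2,\dots,r_p$. Define $\sigma_g\in S_p$ by $gr_jN=r_{\sigma_g(j)}N$ and put $n_i(g):=r_i^{-1}gr_{\sigma_g^{-1}(i)}$. Then
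\begin{equation}\label{eq:wreath}
\theta:G\to N^p\rtimes S_p,\qquad\theta(g):=(n_1(g),\dots,n_p(g))\sigma_g
\end{equation}
is a homomorphism. The \emph{tensor induction} $TB$ of an $N$-$\Cst$-algebra $B$ is $B^{\otimes p}$, with the action of $N^p\rtimes S_p$ pulled back along $\theta$. Up to isomorphism it does not depend on the representatives.

Let $\Icat$ and $\Iloc$ be the thick and the localizing subcategory of $\Kas^G$ generated by the algebras induced from $N$. Both are tensor ideals.

\begin{prp}\label{prp:T}
Tensor induction defines an additive functor $T:\Kas^N\to\Kas^G/\Icat$. It sends semisplit extensions to exact triangles and commutes with countable direct sums.
\end{prp}
\begin{proof}
Let $0\to I\to B\to C\to0$ be semisplit with section $s$. Then $B=I\oplus s(C)$ with completely bounded projections. Hence $TB$ is the direct sum, over $S\subset\{1,\dots,p\}$, of the closed subspaces with the factor $I$ at the places in $S$ and $s(C)$ elsewhere. The summands with $|S|\ge k$ form a $G$-invariant ideal $J_k$. We have $J_p=TI$, $TB/J_1=TC$ and
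$$L_k:=J_k/J_{k+1}=\bigoplus_{|S|=k}I^{\otimes S}\otimes C^{\otimes S^c}.$$
For $0<k<p$ the group $G/N$ permutes the summands freely, so $L_k$ is induced from $N$.

We check that $J_{k+1}\to J_k\to L_k$ is part of an exact triangle. Let $\mathbb M$ be the matrix algebra indexed by the subsets with $k$ elements, with its permutation action. The map $(x_S)\mapsto\sum x_S\otimes e_{SS}$ identifies $L_k$ with a full invariant corner of $L_k\otimes\mathbb M$. The preimage of this corner is a full invariant hereditary subalgebra of $J_k\otimes\mathbb M$, so it is $\KK^G$-equivalent to $J_k$. It is an extension of $L_k$ by $J_{k+1}\otimes\mathbb M$, and it is semisplit by $(x_S)\mapsto\sum(\id^{\otimes S}\otimes s^{\otimes S^c})(x_S)\otimes e_{SS}$.

It follows that $TI\to J_1$ is invertible in $\Kas^G/\Icat$. The extension $0\to J_1\to TB\to TC\to0$ is semisplit by $s^{\otimes p}$. Therefore $TI\to TB\to TC$ is part of an exact triangle in $\Kas^G/\Icat$. In particular $T$ is split exact. It is homotopy invariant, and it is stable because $T(B\otimes\Kop(\cH))=TB\otimes\Kop(\cH^{\otimes p})$. So it factors through $\Kas^N$. Finally, $T(\bigoplus B_i)$ is the direct sum of $\bigoplus TB_i$ and an algebra induced from $N$.
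\end{proof}

\begin{lem}\label{lem:Tpres}
If $B$ is in $\LCI$, then so is $TB$. If $B$ is in $\CC$, then so is $TB$.
\end{lem}
\begin{proof}
Observe first that an object $X\in\Iloc$ with $\Res_G^NX\cong0$ is zero. Indeed, by adjunction $\KK^G_*(-,X)$ vanishes on $\Iloc$.

By Proposition \ref{prp:T}, the algebras $B$ with $\sN_G\otimes TB\in\Iloc$ form a localizing subcategory of $\Kas^N$. Suppose that $B$ is induced from a finite subgroup $H$. Then $TB$ is a direct sum of algebras indexed by the $G$-set $(N/H)^p$, whose stabilizers are finite, so $\sN_G\otimes TB\cong0$. Hence $\sN_G\otimes TB\in\Iloc$ for all $B\in\LCI$. The restriction of this object to $N$ has the tensor factor $\sN_N\otimes B\cong0$. By the observation, $\sN_G\otimes TB\cong0$.

Now let $B\in\CC$ and let $H\le G$ be finite. The restriction of $TB$ to $H\cap N$ is zero, since it has the factor $B$. If $H\not\subset N$, choose the representatives $r_j$ in $H$. Then $\Res_G^HTB$ is the tensor induction from $H\cap N$ to $H$ of a $\KK^{H\cap N}$-contractible algebra. It is zero by Proposition \ref{prp:T} and the observation, both applied to $H$.
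\end{proof}

\begin{thm}\label{thm:gamma}
Let $1\to N\to G\xrightarrow{\pi}Q\to 1$ be an extension of countable groups. If $N$ and $Q$ have the $\gamma$-element, then so does $G$. If $\gamma_N=1$ and $\gamma_Q=1$, then $\gamma_G=1$.
\end{thm}
\begin{proof}
By Section 6 of \cite{AK}, each of the two properties holds for $G$ if it holds for $Q$ and for $\pi^{-1}(H)$ for all finite cyclic $H\le Q$. By induction on $|H|$, we may therefore assume that $Q$ has prime order.

If $\gamma_N=1$, then $\comp=T\comp$ lies in $\LCI$ by Lemma \ref{lem:Tpres}, so $\gamma_G=1$.

Assume that $N$ has the $\gamma$-element, so that $\comp\cong\sP_N\oplus\sN_N$. Then $\comp\cong T\sP_N\oplus T\sN_N$ in $\Kas^G/\Icat$. By Lemma \ref{lem:Tpres}, the source of $w_G\otimes\id_{T\sP_N}$ and the target of $w_G\otimes\id_{T\sN_N}$ are zero. So $w_G$ vanishes in $\Kas^G/\Icat$, that is, it factors through some $X\in\Icat$. For all $X\in\Icat$, $B\in\CC$ and $B'\in\LCI$ we have
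$$\KK^G_*(\sN_G\otimes X,B')=0=\KK^G_*(B,\sP_G\otimes X).$$
It is enough to check this for induced $X$. In that case it follows from the assumption on $N$, because $\Ind_N^G$ is adjoint to restriction on both sides. These equalities show first that $X\cong(\sP_G\otimes X)\oplus(\sN_G\otimes X)$, and then that a morphism $\sN_G\to\Sigma\sP_G$ through either summand is zero. Hence $w_G=0$.
\end{proof}

\section{The linearization theorem}\label{section:4}
In this section $N$ is any countable group and $B$ is a separable $N$-$\Cst$-algebra. A subspace $E\subset B\rtimes N$ is \emph{graded} if it is spanned by elements of the form $bu_g$. A linear map $a:E\to C\rtimes N$ is \emph{graded} if it maps $E\cap Bu_g$ into $Cu_g$ for every $g$. We write $\iota$ for the inclusion of $E$. For a linear map $a$ and $t\in E\otimes D$, we abbreviate $(a\otimes\id_D)(t)$ to $a(t)$.

\begin{defn}\label{def:adm}
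Let $E\subset B\rtimes N$ be a finite-dimensional graded subspace.
\begin{enumerate}
\item A \emph{test element} is an element $t\in E\otimes D$, where $D$ is a unital $\Cst$-algebra, such that $1-t$ is invertible. A linear map $a$ from $E$ to a $\Cst$-algebra is \emph{$t$-admissible} if $1-a(t)$ is invertible.
\item The inclusion $\iota$ is \emph{stably null-homotopic} through $t$-admissible graded maps if there are
\begin{itemize}
\item separable $N$-$\Cst$-algebras $C_1$ and $C$, and an equivariant $\ast$-homomorphism $j:B\oplus C_1\to C$ whose restriction to $B$ has a left inverse in $\Kas^N$,
\item a $t$-admissible graded map $\alpha:E\to C_1\rtimes N$,
\item a norm continuous path of $t$-admissible graded maps $E\to C\rtimes N$ from $j\circ(\iota,\alpha)$ to $j\circ(0,\alpha)$.
\end{itemize}
\end{enumerate}
\end{defn}

We begin by showing that a single test element can force admissible maps to be almost multiplicative.

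\begin{lem}\label{lem:Rota}
Let $W$ be a finite-dimensional operator space and let $\phi:W\to\Bop(\cH)$ be linear. Assume that $1-\phi(w)$ is invertible for every contraction $w\in W\otimes\Bop(\ell^2)$. Then there is an invertible $S\in\Bop(\cH)$ with $\|S\phi(\cdot)S^{-1}\|_{\mathrm{cb}}\le2$.
\end{lem}
\begin{proof}
Multiplying $w$ by scalars, we see that $\phi(w)$ has spectral radius at most $1$ for every contraction $w$. Let $c_n$ be the supremum of $\|\phi(w_1)\cdots\phi(w_n)\|$ over all contractive square matrices $w_1,\dots,w_n$ over $W$ of a common size. This is the completely bounded norm of the product map on the $n$-th Haagerup tensor power of $W$.

For each $n$, choose $w_1,\dots,w_n$ giving at least $c_n/2$ and place them on the superdiagonal of a block matrix. The direct sum $w$ of these block matrices is a contraction, and $\|\phi(w)^n\|\ge c_n/2$ for all $n$. Hence $\limsup c_n^{1/n}\le1$.

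Let $\mathrm{OA}(W)$ be the universal unital operator algebra of $W$. Its part of degree $n$ is the $n$-th Haagerup tensor power of $W$ and is the range of a completely contractive projection (Chapter 6 of \cite{Pis}). So $\phi/2$ extends to a unital homomorphism on $\mathrm{OA}(W)$ of completely bounded norm at most $1+\sum_{n\ge1}2^{-n}c_n<\infty$. By Paulsen's theorem \cite{Pau}, a completely bounded unital homomorphism of an operator algebra into $\Bop(\cH)$ is similar to a completely contractive one.
\end{proof}

\begin{lem}\label{lem:test}
Let $E\subset B\rtimes N$ be a finite-dimensional graded subspace containing elements $m_1,\dots,m_k$ and all their products $m_im_j$. Let $\varepsilon>0$. Then there is a test element $t$ with the following property. Every $t$-admissible map $a:E\to\Bop(\cH)$ is similar to a map $a'=Sa(\cdot)S^{-1}$ such that
$$\|a'\|_{\mathrm{cb}}\le4,\qquad\|a'(m_i)a'(m_j)-a'(m_im_j)\|\le\varepsilon\quad(1\le i,j\le k).$$
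\end{lem}
\begin{proof}
Let $W:=E\oplus\comp^{k\times k}$, regarded as a subspace of the direct sum of $B\rtimes N$ and the commutative $\Cst$-algebra of dimension $k^2$. Put $c:=2/\varepsilon$. For a linear map $a$ on $E$, define a linear map on $W$ by
$$\phi_a(m,(\lambda_{ij})):=\tfrac12a(m)+c\sum_{i,j}\lambda_{ij}\big(a(m_i)a(m_j)-a(m_im_j)\big).$$
Let $w=(\beta,(\beta_{ij}))\in W\otimes\Bop(\ell^2)$ be a contraction. Let $t_w$ be the matrix over $E\otimes\Bop(\ell^2)$, indexed by $0,\dots,k$, whose only non-zero entries are
$$(t_w)_{00}=\tfrac12\beta-c\sum_{i,j}m_im_j\otimes\beta_{ij},\quad (t_w)_{0i}=m_i\otimes1,\quad (t_w)_{i0}=c\sum_jm_j\otimes\beta_{ij}$$
for $1\le i\le k$. The Schur complement of the lower right block of $1-a(t_w)$ is $1-\phi_a(w)$. So one of these operators is invertible if and only if the other is.

For $a=\iota$ we have $\phi_\iota(w)=\beta/2$. Hence the $1-t_w$ are invertible, with bounds on $t_w$ and on the inverses which do not depend on $w$. The family $t:=(t_w)_w$ is therefore a test element with $D=\prod_wM_{k+1}(\Bop(\ell^2))$. If $a$ is $t$-admissible, then Lemma \ref{lem:Rota} applies to $\phi_a$. Restricting $S\phi_a(\cdot)S^{-1}$ to the summands of $W$ gives both estimates.
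\end{proof}

Next we attach a coefficient algebra to an arbitrary test element $t\in E\otimes D$. Choose a basis of $E$ of the form $m_i=b_iu_{g_i}$ and write $t=\sum m_i\otimes d_i$. A \emph{system} is a Hilbert space $V=\bigoplus_{x\in N}V_x$ together with bounded operators $\alpha_i$ such that $\alpha_iV_x\subset V_{g_ix}$ and such that
$$R_\alpha:=\Big(1-\sum_i\alpha_i\otimes d_i\Big)^{-1}\in\Bop(V)\otimes D$$
exists. For $g\in N$, let $\cD_g\subset D$ be the set of all slices
$$\langle\eta|R_\alpha-1|\xi\rangle,\qquad\xi\in V_x,\quad\eta\in V_{gx},$$
where $(V,\alpha)$ runs over all systems and $x$ over $N$.

\begin{lem}\label{lem:rational}
Each $\cD_g$ is a linear space, $\cD_g\cD_h\subset\cD_{gh}$ and $d_i\in\cD_{g_i}$.
\end{lem}
\begin{proof}
The grading of a system can be translated on the right, so $x$ can be prescribed. Sums of slices are then obtained from direct sums of systems. To obtain $d_i$, take a two-dimensional space with orthonormal basis vectors $\xi$ of degree $e$ and $\eta$ of degree $g_i$. Let $\alpha_i=|\eta\rangle\langle\xi|$ and let the other operators be zero.

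Let $f=\langle\eta|R_\alpha-1|\xi\rangle\in\cD_g$ and $f'=\langle\eta'|R_{\alpha'}-1|\xi'\rangle\in\cD_h$. We may assume that $\xi$ and $\eta'$ have the same degree. Then
$$\alpha_i'':=\begin{pmatrix}\alpha_i&|\xi\rangle\langle\eta'|\alpha_i'\\0&\alpha_i'\end{pmatrix}$$
is a system on $V\oplus V'$, and the upper right entry of $R_{\alpha''}$ is $R_\alpha|\xi\rangle\langle\eta'|(R_{\alpha'}-1)$. Hence $ff'+\langle\eta|\xi\rangle f'\in\cD_{gh}$. The second summand is zero unless $g=e$, so it also lies in $\cD_{gh}$.
\end{proof}

Let $\cR\subset(B\rtimes N)\otimes D$ be the closed linear span of the elements $bu_g\otimes f$ with $b\in B$, $g\in N$ and $f\in\cD_g$. By Lemma \ref{lem:rational} it is a Banach algebra containing $t$.

\begin{lem}\label{lem:R}
The following hold.
\begin{enumerate}
\item There is an $N$-operator algebra $A$ such that $\K_*(\cR)\cong F^N_A(B)$.
\item If $N$ has the AP and $B$ is nuclear, then $1-t$ is invertible in $\cR^+$.
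\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $N$ act on $D\otimes\Kop(\ell^2N)$ by $\id\otimes\Ad\lambda$. The closed span $A$ of the elements $f\otimes e_{x,y}$ with $f\in\cD_{x^{-1}y}$ is an invariant subalgebra. Consider the isomorphism
$$(B\otimes D\otimes\Kop(\ell^2N))\rtimes N\cong(B\rtimes N)\otimes D\otimes\Kop(\ell^2N)$$
given by $u_g\mapsto u_g\otimes1\otimes\lambda_g$, followed by conjugation with $\sum_xu_x^{-1}\otimes1\otimes e_{x,x}$. It sends $(b\otimes f\otimes e_{x,y})u_g$ to $x^{-1}(b)u_{x^{-1}y}\otimes f\otimes e_{x,g^{-1}y}$. So it maps $(B\otimes A)\rtimes N$ onto $\cR\otimes\Kop(\ell^2N)$.

(2) Put $s:=(1-t)^{-1}-1\in(B\otimes D)\rtimes N$, with Fourier coefficients $s_g\in B\otimes D$. Let $\rho$ be the regular representation of $B\rtimes N$ on $\cH_B\otimes\ell^2N$ induced from the universal representation of $B$. Then $\alpha_i:=\rho(m_i)$ is a system, and $R_\alpha-1=(\rho\otimes\id)(s)$. Every $\omega\in B^*$ is a vector functional $\langle\eta|\cdot|\xi\rangle$ on $\cH_B$, and
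$$(\omega\otimes\id)(s_g)=\langle\eta\otimes\delta_e|R_\alpha-1|\xi\otimes\delta_{g^{-1}}\rangle\in\cD_g .$$
Let $\psi_n$ be completely positive contractions of finite rank converging pointwise to $\id_B$. By the formula, $(\psi_n\otimes\id)(s_g)$ lies in the algebraic tensor product of $B$ and $\cD_g$. Since it converges to $s_g$, we get $s_gu_g\in\cR$. Now (\ref{eq:AP}) gives $s\in\cR$.
\end{proof}

Part (2) is the only place where the AP is used.

\begin{thm}\label{thm:lin}
Let $N$ have the AP and let $B$ be a separable nuclear $N$-$\Cst$-algebra with $\K_*((B\otimes A)\rtimes N)=0$ for all $N$-operator algebras $A$. Then, for every finite-dimensional graded subspace $E\subset B\rtimes N$ and every test element $t$, the inclusion of $E$ is stably null-homotopic through $t$-admissible graded linear maps.
\end{thm}
\begin{proof}
By Lemma \ref{lem:R}, $1-t$ defines a class in $\K_1(\cR)=0$. So for some $n$ there is a path $(y_\tau)_{\tau\in[0,1]}$ of invertible elements of $1+M_n(\cR)$ from $(1-t)\oplus1_{n-1}$ to $1_n$. We may take it piecewise linear, and such that at each vertex $y_\tau-1$ is a finite sum of terms
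\begin{equation}\label{eq:term}
e_{rs}\otimes bu_g\otimes f,\qquad f=\langle\eta|R_\alpha-1|\xi\rangle\in\cD_g.
\end{equation}
We will write $y_\tau$ as the Schur complement of an expression which is linear in the $d_i$.

Consider one term (\ref{eq:term}), with system $(V,\alpha)$. After passing to a graded reducing subspace containing $\xi$ and $\eta$, we may assume that $V$ is separable. Let $N$ act trivially on $\Bop(V)$ and define a graded map $\alpha:E\to\Bop(V)\rtimes N$ by $\alpha(m_i):=\alpha_iu_{g_i}$. Let $p_x$ be the projection onto $V_x$ and put $U:=\sum_xp_x\otimes u_x$. Then $U(\alpha_i\otimes1)U^*=\alpha(m_i)$. Hence $\alpha$ is $t$-admissible, with $R:=(1-\alpha(t))^{-1}=UR_\alpha U^*$. Since $R-1=\alpha(t)+\alpha(t)R\alpha(t)$, we obtain
\begin{equation}\label{eq:real}
u_g\otimes f=\langle\eta|R-1|\xi\rangle=\sum_i\langle\eta|\alpha_i\xi\rangle\,u_{g_i}\otimes d_i+\langle\eta|\alpha(t)R\alpha(t)|\xi\rangle.
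\end{equation}

From now on let $(V,\alpha)$ be the direct sum of the systems of all terms at all interior vertices, with one summand for each term. Let $J:\comp^n\to V$ send the $s$-th basis vector to the sum of the vectors $\xi$ of the terms with column index $s$. By (\ref{eq:real}), at each interior vertex we can write
\begin{equation}\label{eq:schur}
y_\tau=1-k_\tau(t)-L_\tau\,\alpha(t)R\alpha(t)J.
\end{equation}
Here $k_\tau:E\to M_n(B)\rtimes N$ is a graded linear map, and $-L_\tau$ is the sum of the operators $b\otimes|e_r\rangle\langle\eta|$ over the terms at that vertex. The formula also holds at the endpoints, with $k_0=\iota\oplus0$, $k_1=0$ and $L_0=L_1=0$. It is affine in $(k_\tau,L_\tau)$, so it extends to all $\tau$ by linear interpolation.

Put $\cH:=\comp^n\oplus V$. Let $C_1\subset\Bop(V)$ be the $\Cst$-algebra generated by the $\alpha_i$, let $C_0:=\Kop(\cH)+C_1$, and let
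$$C:=B\otimes\Kop(\cH)+1\otimes C_0\subset B^+\otimes\Bop(\cH),$$
with $N$ acting only on $B^+$. This is an equivariantly split extension of $C_0$ by $B\otimes\Kop(\cH)$. Define $j:B\oplus C_1\to C$ by $j(b,c):=b\otimes e_{11}+1\otimes c$. By stability and split exactness, $j|_B$ has a left inverse in $\Kas^N$.

Finally, define graded maps $a_\tau:E\to C\rtimes N$ by
$$a_\tau(m):=\begin{pmatrix}k_\tau(m)&L_\tau\alpha(m)\\ \alpha(m)J&\alpha(m)\end{pmatrix}.$$
The lower right block of $1-a_\tau(t)$ is invertible, and by (\ref{eq:schur}) its Schur complement is $y_\tau$. So every $a_\tau$ is $t$-admissible. For $\tau=0,1$ the matrix is triangular, so its lower left entry can be scaled to zero through admissible maps. The resulting maps are $j\circ(\iota,\alpha)$ and $j\circ(0,\alpha)$.
\end{proof}

\section{Permanence under extensions}\label{section:5}
In this section we apply tensor induction to the homotopies of Theorem \ref{thm:lin}. Let $N$ again be normal of prime index $p$ in $G$, and let $A\subset\tilde A$ be a $G$-operator algebra. For a separable $N$-$\Cst$-algebra $C$, put
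$$\Phi(C):=\K_1((TC\otimes A)\rtimes G).$$
The next lemma says that admissible maps act on any given class in $\Phi$ as if they were $\ast$-homomorphisms.

\begin{lem}\label{lem:act}
Let $x\in\Phi(B)$. There are a finite-dimensional graded subspace $E\subset B\rtimes N$ and a test element $t$ such that every $t$-admissible graded map $a:E\to C\rtimes N$ determines a class $x_a\in\Phi(C)$, with the following properties.
\begin{enumerate}
\item $x_\iota=x$ and $x_0=0$.
\item $x_a$ is constant along continuous paths of $t$-admissible graded maps.
\item $x_{f\circ a}=\Phi(f)(x_a)$ for every equivariant $\ast$-homomorphism $f:C\to C'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z:=M_{p!}\otimes(\tilde A\rtimes G)$. Regard $G$ as the graph of the homomorphism (\ref{eq:wreath}) in $(N^p\rtimes S_p)\times G$, and then use the regular representation of $S_p$. This gives embeddings
\begin{equation}\label{eq:emb}
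(TC\otimes\tilde A)\rtimes G\subset\big((C\rtimes N)^{\otimes p}\rtimes S_p\big)\otimes(\tilde A\rtimes G)\subset(C\rtimes N)^{\otimes p}\otimes Z,
\end{equation}
natural in $C$. In the middle algebra, $(TC\otimes A)\rtimes G$ is the closed span of the elements
\begin{equation}\label{eq:elem}
(c_1u_{n_1(g)}\otimes\cdots\otimes c_pu_{n_p(g)})\sigma_g\otimes zu_g,\qquad c_i\in C,\ z\in A,\ g\in G.
\end{equation}

After replacing $A$ by a matrix algebra over it, we can represent $x$ by an invertible element $1+X$, where $X$ is a finite sum of elements (\ref{eq:elem}) for $C=B$. Choose another such finite sum $Y$ with
\begin{equation}\label{eq:inv}
\|X+Y+XY\|<4^{-p}/2,\qquad\|X+Y+YX\|<4^{-p}/2.
\end{equation}
Let $m_1,\dots,m_k$ be the tensor factors $c_iu_{n_i(g)}$ occurring in $X$ and $Y$, normalized to have norm one. Let $E$ be spanned by the $m_i$ and the $m_im_j$. In the last algebra of (\ref{eq:emb}) we can write
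$$X=\sum_Im_I\otimes X_I,\qquad Y=\sum_Im_I\otimes Y_I,$$
where $m_I=m_{i_1}\otimes\cdots\otimes m_{i_p}$ and $X_I,Y_I\in Z$. Choose $\varepsilon>0$ with
\begin{equation}\label{eq:eps}
p\,16^{p-1}\varepsilon\sum_{I,J}\|X_I\|\|Y_J\|<1/2,
\end{equation}
and let $t$ be given by Lemma \ref{lem:test}.

Let $a:E\to C\rtimes N$ be graded and $t$-admissible, and put $\hat a:=a^{\otimes p}\otimes\id_Z$. Since $a$ is graded and $a^{\otimes p}$ commutes with permutations, $\hat a(X)$ and $\hat a(Y)$ are again sums of elements (\ref{eq:elem}). So they lie in $(TC\otimes A)\rtimes G$. We claim that $1+\hat a(X)$ is invertible in the unitization of this algebra.

Represent $C\rtimes N$ faithfully on a Hilbert space, and let $a'=Sa(\cdot)S^{-1}$ be as in Lemma \ref{lem:test}. We have
$$(1+\hat a'(X))(1+\hat a'(Y))-1=\hat a'(X+Y+XY)+\big(\hat a'(X)\hat a'(Y)-\hat a'(XY)\big).$$
The first term has norm less than $1/2$, by (\ref{eq:inv}) and $\|\hat a'\|\le4^p$. The second term is a sum over $I$ and $J$. In each summand, replace the $p$ factors $a'(m_i)a'(m_j)$ by $a'(m_im_j)$ one at a time. All factors have norm at most $16$, so by (\ref{eq:eps}) the second term also has norm less than $1/2$.

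Conjugating back by $S^{\otimes p}\otimes1$, we find that $(1+\hat a(X))(1+\hat a(Y))-1$ has spectral radius less than $1$. Its Neumann series therefore converges, and it does so in the closed subalgebra $(TC\otimes A)\rtimes G$. The same argument applies with $X$ and $Y$ exchanged. This proves the claim.

Set $x_a:=[1+\hat a(X)]$. The element $\hat a(X)$ does not involve $S$, and it depends continuously and naturally on $a$. This gives (1)--(3).
\end{proof}

\begin{prp}\label{prp:prime}
Let $N$ be a normal subgroup of prime index in $G$. If $N$ has the AP and satisfies the operator BCC, then $G$ satisfies the operator BCC.
\end{prp}
\begin{proof}
Let $A_0$ be a $G$-operator algebra and take $A:=\sN_G\otimes A_0$. For every separable $N$-$\Cst$-algebra $C$, Lemma \ref{lem:F} (2) and (\ref{eq:acyclic}) give
$$F^G_A(\Ind_N^GC)\cong F^N_{A_0}(C\otimes\sN_G)=0.$$
Hence $F^G_A$ factors through $\Kas^G/\Icat$. By Proposition \ref{prp:T}, $\Phi$ is an additive functor on $\Kas^N$ which is half exact on semisplit extensions. In particular
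$$\Phi(\sP_N)\to\Phi(\comp)\to\Phi(\sN_N)$$
is exact. The first group vanishes because $T\sP_N\otimes\sN_G\cong0$ by Lemma \ref{lem:Tpres}.

Let $B$ be a nuclear representative of $\sN_N$, which exists by Lemma \ref{lem:nuc}. Let $x\in\Phi(B)$ and choose $E$ and $t$ by Lemma \ref{lem:act}. In view of (\ref{eq:acyclic}), Theorem \ref{thm:lin} applies and gives $j:B\oplus C_1\to C$ and $\alpha$ as in Definition \ref{def:adm}. Consider
$$z:=x_{(\iota,\alpha)}-x_{(0,\alpha)}\in\Phi(B\oplus C_1)\cong\Phi(B)\oplus\Phi(C_1).$$
By Lemma \ref{lem:act} (1) and (3), applied to the two projections, we have $z=(x,0)$. By Lemma \ref{lem:act} (2) and (3), we have $\Phi(j)(z)=0$. Since $j|_B$ has a left inverse in $\Kas^N$, it follows that $x=0$.

Thus $\Phi(\sN_N)=0$, and so $\K_1((\sN_G\otimes A_0)\rtimes G)=\Phi(\comp)=0$. Replacing $A_0$ by its suspension gives the same for $\K_0$.
\end{proof}

\begin{thm}\label{thm:main}
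Let $1\to N\to G\xrightarrow{\pi}Q\to 1$ be an extension of countable groups. Assume that $N$ has the AP and satisfies the operator BCC. Then the following hold.
\begin{enumerate}
\item If $Q$ satisfies the operator BCC, for instance if $Q$ is finite, then so does $G$.
\item If $Q$ satisfies the BCC with coefficients, then so does $G$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $H\le Q$ be finite cyclic. The group $\pi^{-1}(H)$ is reached from $N$ by a sequence of extensions of prime index, and all groups in the sequence have the AP. So $\pi^{-1}(H)$ satisfies the operator BCC by Proposition \ref{prp:prime}.

Let $A_0$ be a $G$-operator algebra and put $A:=\sN_G\otimes A_0$. The functor $\Psi(B):=F^G_A(\pi^*B)$ on $\Kas^Q$ is homological and commutes with countable direct sums. By Lemma \ref{lem:F} (2) and (\ref{eq:acyclic}), it vanishes on the algebras induced from finite cyclic subgroups. These generate $\LCI$ by Sections 3 and 6 of \cite{AK}. Hence $\Psi(\sP_Q)=0$, and Lemma \ref{lem:F} (3) gives
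$$F^G_{A_0}(\sN_G)=\Psi(\comp)\cong\Psi(\sN_Q)\cong F^Q_{A'}(\sN_Q).$$
This proves (1). It also proves (2), because $A'$ is a $\Cst$-algebra when $A_0$ is.
\end{proof}

\begin{cor}\label{cor:class}
The class of countable groups which have the AP and satisfy the operator BCC is closed under subgroups, extensions, finite-index overgroups and wreath products with finite groups. It contains all amenable groups and all hyperbolic groups. Every group in it satisfies the BCC with coefficients and finite wreath products in the sense of \cite{NP}.
\end{cor}
\begin{proof}
Subgroups were treated in Section \ref{section:2} and extensions in Theorem \ref{thm:main}. A subgroup of finite index contains a normal subgroup of finite index. For finite $H$, the group $N\wr H$ is a finite extension of a finite power of $N$. Amenable groups have $\gamma=1$ by \cite{HK}. Hyperbolic groups are weakly amenable \cite{Oza} and satisfy the operator BCC by Proposition \ref{prp:hyp}.
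\end{proof}

\begin{remk}
The converse of Theorem \ref{thm:lin} holds for all $N$ and $B$. Indeed, Lemma \ref{lem:act} and the second paragraph of the proof of Proposition \ref{prp:prime} are valid with $G=N$ and $p=1$. So for a group with the AP, the operator BCC is equivalent to the existence of the linear homotopies of Definition \ref{def:adm} for a nuclear model of $\sN_N$.
\end{remk}

\appendix
\section{Operator algebra coefficients for hyperbolic groups}\label{section:App}
In this appendix we check that Lafforgue's theorem gives the operator BCC. The deduction follows the one for $\Cst$-coefficients in \cite{Laf10,Laf12}.

Let $G$ be a hyperbolic group with word length $|\cdot|$, and let $\gamma\in\KK^G(\comp,\comp)$ be its $\gamma$-element. We use two results.
\begin{itemize}
\item (Lafforgue \cite{Laf12}.) For every $s>0$ there are representations $\pi^\pm$ of $G$ by adjointable operators on Hilbert $C[0,1]$-modules $\cE^\pm$, with $\|\pi^\pm(g)\|\le C_se^{s|g|}$, and an operator $F:\cE^+\to\cE^-$ which is invertible and equivariant modulo compact operators. The fibre at $0$ is a Kasparov cycle representing $1-\gamma$, and the fibre at $1$ is zero.
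\item (Roe \cite{Roe}.) There are constants $d$ and $\kappa$ such that, for every integer $r\ge1$, the group $G$ has a partition into sets of diameter at most $\kappa r$ for which each ball of radius $r$ meets at most $d$ of the sets.
\end{itemize}

\begin{prp}\label{prp:hyp}
Hyperbolic groups satisfy the operator BCC.
\end{prp}
\begin{proof}
Let $A$ be a $G$-operator algebra. For a finite sum $Z=\sum Z_gu_g\in A\rtimes G$ and $\pi=\pi^\pm$, put $Z^\pi:=\sum\pi(g)\otimes Z_gu_g$. The map $Z\mapsto Z^\pi$ is multiplicative.

Suppose that $Z$ is supported in the ball of radius $r$, and work in the regular representation, with the right invariant metric on $G$. Let $U$ be a set of the partition and let $x_0\in U$. On vectors supported in $U$, the operator $\bigoplus_x\pi(xx_0^{-1})$ intertwines $1\otimes Z$ with $Z^\pi$. On the $r$-neighbourhood of $U$, this operator and its inverse have norm at most $C_se^{s(\kappa+1)r}$. Since each point lies in at most $d$ of these neighbourhoods,
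$$\|Z^\pi\|\le d\,C_s^2e^{2s(\kappa+1)r}\|Z\|.$$
Applying this to the powers of $Z$, we see that the spectral radius of $Z^\pi$ is at most $e^{2s(\kappa+1)r}\|Z\|$.

Let $x\in\K_1(A\rtimes G)$. After passing to matrices over $A$, write $x=[1+X]$ with $X$ finitely supported. Choose a finitely supported $Y$ such that $X+Y+XY$ and $X+Y+YX$ have norm less than $1$. For small $s$, the estimate shows that $1+X^{\pi^\pm}$ is invertible, with inverse given by a Neumann series in $X^{\pi^\pm}$ and $Y^{\pi^\pm}$.

Let $\cE:=\cE^+\oplus\cE^-$ and let $F'$ be a parametrix of $F$. Choose an invertible operator $\Omega$ on $\cE$ which agrees with $\left(\begin{smallmatrix}0&-F'\\F&0\end{smallmatrix}\right)$ modulo compact operators. Then $\rho^+:=\Omega(\pi^+\oplus0)\Omega^{-1}$ and $\rho^-:=0\oplus\pi^-$ differ by compact operators. Hence
$$(1+X^{\rho^+})(1+X^{\rho^-})^{-1}\in1+\Kop(\cE)\otimes(A\rtimes G).$$
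Embedding $\cE$ in the standard Hilbert $C[0,1]$-module, we obtain a path of invertible elements of $1+\Kop\otimes(A\rtimes G)$. At $1$ it is the identity. At $0$ it is the usual quasihomomorphism formula for the action of the Kasparov class $1-\gamma$ on $x$. So $1-\gamma$ acts as zero on $\K_1(A\rtimes G)$ and, by suspension, on $\K_0(A\rtimes G)$. The range of this action is $F^G_A(\sN_G)$.
\end{proof}

\end{document}
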